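\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage{fullpage}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}
\title{Iterations of monotone random maps and the memory of noisy one-dimensional systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine how long an attractive nearest neighbor system with positive rates can remember its initial state when its rules may vary with the site and with time. If all transition probabilities are at least $\delta$, the iterated random maps of a system of $N$ sites coalesce within $N^{O(\log(1/\delta))}$ rounds. The order of the exponent is optimal: for small $\delta$, some systems keep a bit for $N^{c\log(1/\delta)}$ rounds. On the infinite line the memory can last forever, so the positive rates theorem of Gray (1982) does not extend to such rules. The results cover spin systems in continuous time. They also show that broadcasting on the noisy two-dimensional grid is possible with monotone gates that depend on the vertex.
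\end{abstract}

\section{Introduction}

A one-dimensional system with local interactions, in which every transition has positive probability, was long expected to forget its initial state. This is the positive rates conjecture. It was disproved by \citet{Gacs86,Gacs01} with a very large automaton, and it remains open for some of the simplest models; see \citet{GM} for its present status.

The main affirmative result concerns spin systems on $\{0,1\}^{\Z}$ in which the flip rate at $x$ depends only on the spins at $x-1$, $x$ and $x+1$. Such a system is called attractive if the rate of the transition $0\to1$ is nondecreasing in the neighboring spins and the rate of $1\to0$ is nonincreasing. The following theorem is due to \citet{Gray}; see also \citet{Liggett}, Chapter III.

\begin{theo}\label{gray}
An attractive nearest neighbor spin system on $\Z$ is ergodic if its rates are strictly positive, constant in time and periodic in space.
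\end{theo}

Three questions about this class of systems are left unanswered.

\paragraph{1.} How long can a segment of $N$ sites remember? For one-dimensional stochastic Ising models, reversibility gives fast relaxation \citep{HS}. Without reversibility or a weak interaction condition, we know of no general bound better than the trivial one, which is exponential in $N$.

\paragraph{2.} Does the infinite system still forget when its rates vary in space and time, while staying bounded away from zero? \citet{Cirelson} built an inhomogeneous one-dimensional automaton that stores a bit forever, but his scheme moves bits past one another. An attractive nearest neighbor system behaves like a planar monotone circuit, and in such circuits wires cannot cross \citep{McColl}.

\paragraph{3.} A related question arises in information theory. \citet{MMP} conjectured that a bit placed at the root of a noisy two-dimensional grid is eventually lost when all vertices use the same gate. Their conjecture, which is close to the percolation games of \citet{HMM}, is proved in the recent preprint \cit[]{} arXiv:2612.34641. That preprint lists gates varying with the vertex among its open questions.

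\medskip
We answer these questions. On $N$ sites, every system of the class forgets in polynomial time, however its rules vary (Theorem \ref{upper}). Some systems do need polynomial time, with an exponent of the same order $\log(1/\delta)$, where $\delta$ is the noise level (Theorem \ref{lower}). On $\Z$, suitable rules keep a bit forever (Theorem \ref{infinite}). They use only AND, OR and copy gates, so broadcasting is possible even with monotone gates.

For the upper bound, we follow a totally ordered family of configurations under the random maps and count its distinct members. This count contracts in conditional mean, over time windows that lengthen as the count decreases. We use the classical fact, also central to Gray's proof, that a single interface remains a single interface. The new ingredient is Lemma \ref{merge}: a discrepancy that carries only one bit disappears with probability of order $\delta$, whatever its size. For the lower bounds, we combine a hierarchy in the spirit of \citet{Cirelson} with the series-parallel amplification of \citet{MS}. The work there is to draw the hierarchy without crossings while keeping its error probability bounded over all scales.

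Section \ref{general} contains the main statements and Section \ref{examples} their applications. Open points are collected in Section \ref{conc}, and all proofs are in Section \ref{proofs}.

\section{General results}\label{general}

Let $E=\{0,1\}^N$, with the coordinatewise order. An \emph{update} is a pair $(x,p)$, where $x\in\{1,\ldots,N\}$ and $p:E\to[0,1]$. Given a uniform random variable $V$ on $[0,1]$, it replaces $\eta(x)$ by $\mathbf{1}\{V\leq p(\eta)\}$ and leaves the other sites unchanged. A \emph{system} prescribes, for each $t\in\Z$, a finite list of updates called round $t$. Different updates use independent uniform variables. We write $f_t:E\to E$ for the random map of round $t$, and $f_s^t=f_t\circ\cdots\circ f_s$.

Fix $\delta\in(0,1/2]$. We work under two assumptions.

\paragraph{A1} For each update $(x,p)$, the function $p$ is nondecreasing and depends only on the sites within distance $1$ of $x$.

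\paragraph{A2} For each update, $\delta\leq p\leq1-\delta$. Every site is updated at least once in every round.

\medskip
The \emph{memory time} of a system is the first $t$ such that the laws of $f_1^t(\eta)$ and $f_1^t(\eta')$ are within $1/2$ in total variation for all $\eta,\eta'$. We denote by $\tau(N,\delta)$ its supremum over all systems satisfying {\bf A1-A2}.

\subsection{Coalescence in polynomial time}

\begin{theo}\label{upper}
For every $b\in(1,3/2)$ there is a constant $C_b$ with the following property. Let $K=\lceil C_b/\delta\rceil$. Under {\bf A1-A2}, for all $s\in\Z$ and $j\geq0$,
$$\P\left(f_{s+1}^{s+K^j}\mbox{ is not constant}\right)\leq Nb^{-j}.$$
In particular,
$$\tau(N,\delta)\leq K^{\lceil\log_b(2N)\rceil}\quad\mbox{and}\quad\limsup_{N\to\infty}\frac{\log\tau(N,\delta)}{\log N}\leq\frac{\log K}{\log b}.$$
\end{theo}

\paragraph{Notes}
\begin{enumerate}
\item The bound also applies to the backward iterations $f_{-t}^0$. If all rounds are identical, it shows that the chain mixes in polynomial time. It also shows that coupling from the past \citep{PW} samples the stationary law after polynomially many rounds on average. Neither reversibility nor translation invariance is needed.
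\item By conditioning, the rules may be random, provided that they are independent of the variables $V$. For instance, $p$ may be a logistic function of the neighboring spins, with nonnegative coefficients, and of bounded exogenous covariates with arbitrary dependence in space and time.
\end{enumerate}

\subsection{Systems with a long memory}

A \emph{gate} is one of the four functions $y\wedge z$, $y\vee z$, $y$, $z$ of two bits $(y,z)$. A \emph{gate system} is a system in which each round updates the odd sites and then the even sites, with
\begin{equation}\label{gate}
p(\eta)=\delta+(1-2\delta)\,g\left(\eta(x-1),\eta(x+1)\right).
\end{equation}
The gate $g$ may depend on the site and on the round. The two end sites use the gate that copies their only neighbor. Gate systems satisfy {\bf A1-A2}.

\begin{theo}\label{lower}
There are constants $\delta_0>0$ and $C$ such that, for $\delta\leq\delta_0$,
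$$\liminf_{N\to\infty}\frac{\log\tau(N,\delta)}{\log N}\geq\frac{\log(1/\delta)-C}{\log16}.$$
The bound is achieved by gate systems.
\end{theo}

\paragraph{Note.} Together, Theorems \ref{upper} and \ref{lower} show that for $\delta$ small enough and $N\geq N_0(\delta)$,
$$N^{0.36\log(1/\delta)}\leq\tau(N,\delta)\leq N^{2.47\log(1/\delta)}.$$

\subsection{Permanent memory on the infinite line}

Gate systems are also well defined on $\{0,1\}^{\Z}$. For a bit $\beta$, let $\overline\beta$ be the configuration identically equal to $\beta$.

\begin{theo}\label{infinite}
There are constants $\delta_0>0$ and $C$ such that, for every $\delta\leq\delta_0$, some gate system on $\Z$ has the two following properties.
\begin{enumerate}
\item For $\beta\in\{0,1\}$ and all $s\leq0$, $\P\left(f_s^0(\overline\beta)(0)=\beta\right)\geq1-C\delta$.
\item For every $t\geq1$ there is a function $\phi_t$ of the sites in $[-2t,2t]$ such that, for all $\eta$,
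$$\P\left(\phi_t(f_1^t(\eta))=\eta(0)\right)\geq1-C\delta.$$
\end{enumerate}
\end{theo}

\paragraph{Note.} By the first point, the backward iterations from $\overline0$ and $\overline1$ have different limits, so the system has two distinct phases. By the second, one initial bit stays readable at all later times.

\section{Examples}\label{examples}

\subsection{Spin systems in continuous time}

Consider attractive nearest neighbor spin systems whose flip rates $c_x(t,\eta)$ are measurable in $t$ and lie in $[\delta,1]$. Define the memory time as above, with $t$ now real, and let $\tau_c(N,\delta)$ be its supremum over such systems on $N$ sites.

\begin{prop}\label{cont}
\begin{enumerate}
\item For $b\in(1,3/2)$ and $K=\lceil2C_b/\delta\rceil$, we have
$$\tau_c(N,\delta)\leq2(1+\log N)K^{\lceil\log_b(4N)\rceil}.$$
\item For small $\delta$, Theorem \ref{lower} holds for $\tau_c$, with $\delta$ replaced by $\delta\log(1/\delta)$ on the right-hand side.
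\item For small $\delta$, there is such a system on $\Z$, defined for $t\in\R$, with the following properties. Started from $\overline\beta$ at any negative time, it has spin $\beta$ at the origin at time $0$ with probability at least $1-C\delta\log(1/\delta)$. Started at time $0$ from two configurations that differ at the origin, it has laws at total variation distance at least $1-C\delta\log(1/\delta)$ at all later times.
\end{enumerate}
\end{prop}

\paragraph{Note.} The third point shows that Theorem \ref{gray} cannot be extended to rates that vary arbitrarily in space and time.

\subsection{Broadcasting on the two-dimensional grid}

In the model of \citet{MMP}, the vertices are the pairs $(x,n)$ with $|x|\leq n$ and $x+n$ even. The root $(0,0)$ holds a uniform bit. Each vertex sends its bit to $(x-1,n+1)$ and $(x+1,n+1)$, and each edge independently flips it with probability $\delta$. A vertex with two parents applies a Boolean function to the bits received. A vertex with one parent copies the bit received.

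\begin{prop}\label{broad}
For small $\delta$, gates can be assigned to the vertices so that, for every $n$, the root can be recovered from layer $n$ with error probability at most $C\delta$.
\end{prop}

\section{Conclusion}\label{conc}

With arbitrary inhomogeneous rules and small noise, the longest memory of an attractive nearest neighbor system is $N^{\Theta(\log(1/\delta))}$ on $N$ sites, and it is infinite on $\Z$. We have not found the exact constant in the exponent. Our examples vary in both space and time, so they leave open how far the upper bound can be lowered when the rules are constant in time. Our arguments say nothing about systems that are not attractive.

\section{Proofs of the results}\label{proofs}

\subsection{Proof of Theorem \ref{upper}}

Let $u\geq l$ be two configurations. We say that $\xi$ has type $(l|u)$ if, for some $k\in\{0,\ldots,N\}$, it agrees with $l$ on the sites $\leq k$ and with $u$ on the sites $>k$. Type $(u|l)$ is defined in the same way. An update at $x$ is called \emph{mixed} for a pair $(\xi,\xi')$ if the restrictions of $\xi$ and $\xi'$ to the sites within distance $1$ of $x$ are not comparable. Point 1 of the next lemma is the classical interface property.

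\begin{lem}\label{inter}
Let $f$ be the map of one update at $x$, for any fixed value of $V$. Let $\xi$ have type $(l|u)$ and let $\xi'$ have type $(u|l)$.
\begin{enumerate}
\item $f(\xi)$ has type $(f(l)|f(u))$, and $f(\xi')$ has type $(f(u)|f(l))$.
\item If the update is not mixed for $(\xi,\xi')$, then $f(\xi\wedge\xi')=f(\xi)\wedge f(\xi')$.
\item If it is mixed, then $f(\xi)\wedge f(\xi')$ agrees with $f(l)$ outside $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k$ and $k'$ be cut points of $\xi$ and $\xi'$.

1. If $x\notin\{k,k+1\}$, the neighborhood of $x$ lies on one side of the cut, and the same cut works for $f(\xi)$. Otherwise $f(\xi)$ agrees with $f(l)$ to the left of $x$ and with $f(u)$ to the right of $x$. Its value at $x$ lies between $f(l)(x)$ and $f(u)(x)$, so it equals one of them. The argument for $\xi'$ is the same.

2. Near $x$, the configuration $\xi\wedge\xi'$ coincides with the smaller of $\xi$ and $\xi'$, and $f$ is monotone.

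3. There are sites $y,z\in\{x-1,x,x+1\}$ with $\xi(y)<\xi'(y)$ and $\xi(z)>\xi'(z)$. Both $\xi$ and $\xi'$ lie between $l$ and $u$, so $l=0$ and $u=1$ at $y$ and at $z$. This forces $y\leq k<z$ and $y\leq k'<z$, whence $k,k'\in\{x-1,x\}$. Thus $\xi=l$ to the left of $x$ and $\xi'=l$ to the right of $x$. The update does not change these sites.
\end{proof}

A \emph{chain} is a finite sequence $\mathcal C=(\eta_0\geq\cdots\geq\eta_n)$ in $E$. Its \emph{rank} is
$$r(\mathcal C)=\#\{j:\eta_{j-1}\neq\eta_j\}\leq N.$$
Our maps send chains to chains and never increase the rank.

Let $G$ be the map of one round, and let $F$ be the composition of the next $t\geq0$ rounds. Fix $\eta\geq\eta'$, and set $u=G(\eta)$ and $l=G(\eta')$. Let $\xi_i$ agree with $l$ on the sites $<i$ and with $u$ on the sites $\geq i$. Let $\xi'_i$ agree with $u$ on the sites $\leq i$ and with $l$ on the sites $>i$. This gives two chains from $u$ to $l$,
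$$(\xi_1,\ldots,\xi_{N+1})\quad\mbox{and}\quad(\xi'_N,\ldots,\xi'_0).$$
We denote by $r^+$ and $r^-$ the ranks of their images under $F$, and we set $D=\{F(u)=F(l)\}$.

\begin{lem}\label{merge}
Under {\bf A1-A2}, we have $\displaystyle\P(D)\geq\frac{\delta}{32}\,\P\left(r^+\leq1,\ r^-\leq1\right)^2$.
\end{lem}

\begin{proof}
For $1\leq i\leq N$, let $A_i=\{F(\xi_i)=F(u)\}$ and $B_i=\{F(\xi'_i)=F(u)\}$. The events $A_i$ decrease with $i$ and the events $B_i$ increase with $i$.

Let $Q$ be the probability conditioned on a given trajectory of $\eta$ through all the updates of $G$ and $F$. Prescribing a trajectory confines each variable $V$ to an interval, namely $[0,p]$ if the new spin is $1$ and $(p,1]$ if it is $0$. Hence $Q$ is a product measure on a product of intervals. On this set $u$ and $F(u)$ are fixed, while $l$, $F(\xi_i)$, $F(\xi'_i)$ and $F(\xi_i\wedge\xi'_i)$ are nonincreasing functions of the variables $V$. It follows that $A_i$, $B_i$,
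$$H_i=\{F(\xi_i\wedge\xi'_i)=F(u)\}\quad\mbox{and}\quad J_i=\{l(i)=u(i)\}$$
are decreasing events. By the inequality of \citet{Harris}, any two of them are positively correlated under $Q$.

\medskip\noindent\emph{Step 1. For each $i$, we have $Q(D)\geq\frac\delta2\,Q(A_i\cap B_i)$.}

Run $\xi_i$ and $\xi'_i$ through the updates of $F$. Let $M$ be the event that some update is mixed for the current pair.

Outside $M$, point 2 of Lemma \ref{inter} gives $F(\xi_i\wedge\xi'_i)=F(\xi_i)\wedge F(\xi'_i)$, so $(A_i\cap B_i)\setminus M\subset H_i$. On $J_i$ we have $\xi_i\wedge\xi'_i=l$, so $H_i\cap J_i\subset D$. Next, consider the last update of site $i$ in $G$. If $u(i)=0$, then $J_i$ is certain. If $u(i)=1$, the variable $V$ of this update is uniform on an interval $[0,p]$ with $p\geq\delta$, and $V\leq\delta$ implies $l(i)=1$. Thus $Q(J_i)\geq\delta$, and Harris' inequality gives
\begin{equation}\label{nomix}
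Q(D)\geq\delta\,Q(H_i)\geq\delta\,Q\left((A_i\cap B_i)\setminus M\right).
\end{equation}

Now condition further on the variables $V$ of $G$, and on the trajectories of $\xi_i$ and $\xi'_i$ through $F$. The remaining variables are still independent and uniform on intervals. The event $A_i\cap B_i\cap M$ is determined by this information; suppose that it occurs. The last mixed update, say at site $x$, is determined as well.

By points 1 and 3 of Lemma \ref{inter}, just after this update the image of $l$ agrees outside $x$ with the minimum of the images of $\xi_i$ and $\xi'_i$. If this minimum is $0$ at $x$, they agree at $x$ too, by monotonicity. If it is $1$, then the images of $\xi_i$, $\xi'_i$ and $u$ all received the spin $1$. In that case the variable $V$ of the update is conditionally uniform on an interval $[0,p]$ with $p\geq\delta$. With conditional probability at least $\delta$ we have $V\leq\delta$, and then the image of $l$ also receives the spin $1$.

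So, with conditional probability at least $\delta$, the image of $l$ equals the minimum of the two images just after the last mixed update. By point 2 of Lemma \ref{inter}, this equality persists to the end, and then $F(l)=F(\xi_i)\wedge F(\xi'_i)=F(u)$. Therefore $Q(D)\geq\delta\,Q(A_i\cap B_i\cap M)$. Adding this to (\ref{nomix}) completes Step 1.

\medskip\noindent\emph{Step 2. The event $\Omega_1=\bigcup_i(A_i\cap B_i)$ satisfies $\P(D)\geq\frac\delta8\,\P(\Omega_1)^2$.}

On $\Omega_1$, let $I$ be the smallest index for which $A_I\cap B_I$ occurs. Choose a median $i$ of $I$ under $Q(\cdot\mid\Omega_1)$; there is nothing to prove if $Q(\Omega_1)=0$. On $\Omega_1$, the inequality $I\geq i$ implies $A_i$, and $I\leq i$ implies $B_i$. Hence $Q(A_i)$ and $Q(B_i)$ are at least $Q(\Omega_1)/2$. Step 1 and Harris' inequality give $Q(D)\geq\frac\delta8\,Q(\Omega_1)^2$. We average over the trajectory of $\eta$ and apply Jensen's inequality.

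\medskip\noindent\emph{Step 3.}
Assumptions {\bf A1-A2} are invariant under exchanging $0$ and $1$ and replacing $V$ by $1-V$. This exchanges the roles of $u$ and $l$. So the bound of Step 2 also holds for
$$\Omega_0=\bigcup_{i=1}^N\left\{F(\xi_{i+1})=F(\xi'_{i-1})=F(l)\right\}.$$
We claim that $\{r^+\leq1,r^-\leq1\}\subset\Omega_0\cup\Omega_1$. On the event on the left, every $F(\xi_i)$ and every $F(\xi'_i)$ equals $F(u)$ or $F(l)$. Let $i$ be the largest index in $\{1,\ldots,N\}$ with $F(\xi_i)=F(u)$. Then $F(\xi_{i+1})=F(l)$. If $F(\xi'_i)=F(u)$, then $\Omega_1$ occurs. Otherwise $F(\xi'_i)=F(l)$, hence $F(\xi'_{i-1})=F(l)$, and $\Omega_0$ occurs. This proves the claim. One of $\Omega_0$ and $\Omega_1$ therefore has probability at least $\frac12\P(r^+\leq1,r^-\leq1)$, and the lemma follows.
\end{proof}

We turn to the theorem. Let $R(t)$ be the supremum of $\E\,r(f_1^t(\mathcal C))$ over all chains $\mathcal C$ and all systems on $N$ sites satisfying {\bf A1-A2}. This function is nonincreasing, and $R(0)=N$. Fix $\lambda\in(2/3,1/b)$, and set $\kappa=3-2/\lambda\in(0,1)$ and $\gamma=\kappa^2/128$.

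We first show that, with $F$ and $G$ as above,
\begin{equation}\label{contract}
\E\,r\left(F\circ G(\mathcal C)\right)\leq(1-\gamma\delta)\,r(\mathcal C)\quad\mbox{whenever }r(\mathcal C)\geq\lambda R(t).
\end{equation}
After removing repetitions, write $\mathcal C=(\eta_0,\ldots,\eta_n)$ with $n=r(\mathcal C)\geq1$. Let $r_j^\pm$ and $D_j$ be the objects attached to the pair $(\eta_{j-1},\eta_j)$, and let $\pi_j=\P(D_j)$.

Concatenating over $j$ the chains $(\xi_1,\ldots,\xi_{N+1})$ gives a single chain. It is independent of $F$, and its image under $F$ has rank $\sum_jr_j^+$. Hence $\sum_j\E r_j^+\leq R(t)$, and likewise $\sum_j\E r_j^-\leq R(t)$. Since $r_j^\pm\geq1$ outside $D_j$, we have $\P(r_j^\pm\geq2)\leq\E r_j^\pm-1+\pi_j$. Consequently
$$\P\left(r_j^+\leq1,\ r_j^-\leq1\right)\geq3-2\pi_j-\E r_j^+-\E r_j^-.$$
Let $\overline\pi$ be the average of the $\pi_j$. Lemma \ref{merge} and Jensen's inequality give
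$$\overline\pi\geq\frac{\delta}{32}\left(3-2\overline\pi-\frac{2R(t)}{n}\right)_+^2\geq\frac{\delta}{32}\,(\kappa-2\overline\pi)_+^2.$$
Either $\overline\pi\geq\kappa/4$, or the right-hand side is at least $\delta\kappa^2/128$. In both cases $\overline\pi\geq\gamma\delta$. The left-hand side of (\ref{contract}) equals $n(1-\overline\pi)$, so (\ref{contract}) holds.

Now take any chain. Apply $t$ rounds to it, followed by $K-1$ blocks of $t+1$ rounds. Let $r_k$ be the rank after $k$ blocks, so that $\E r_0\leq R(t)$, and let $Z_k=r_k\mathbf 1\{r_k\geq\lambda R(t)\}$. The blocks are independent and $r_k$ is nonincreasing. So (\ref{contract}) shows that the conditional mean of $Z_{k+1}$, given the rounds before block $k+1$, is at most $(1-\gamma\delta)Z_k$. Since $r_k\leq\lambda R(t)+Z_k$, we obtain
$$R\left(K(t+1)-1\right)\leq\left(\lambda+e^{-(K-1)\gamma\delta}\right)R(t).$$
Choose $C_b$ such that $\lambda+e^{-(C_b-1)\gamma}\leq1/b$. By induction, $R(K^j-1)\leq Nb^{-j}$ for all $j$. A monotone map is constant exactly when it sends the chain $(\overline1,\overline0)$ to a chain of rank $0$. This gives the first bound of the theorem, and the others follow from the coupling inequality. $\square$

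\subsection{Reliable channels without crossings}\label{channels}

The remaining proofs rest on one construction. Consider the directed lattice with vertices $(x,n)\in\Z^2$, $x+n$ even, and edges from $(x,n)$ to $(x\pm1,n+1)$. A vertex is \emph{even} if both its coordinates are even. Each vertex has a gate and each edge carries a bit. The vertices are \emph{faulty} independently, each with probability at most $\varepsilon$. A vertex that is not faulty applies its gate to its two incoming bits and sends the result along both outgoing edges. A faulty vertex may send arbitrary bits.

A \emph{channel} from $v$ to $w$ consists of
\begin{itemize}
\item a set of interior vertices with their gates, each lying on a directed path from $v$ to $w$ through interior vertices;
\item an entrance edge leaving $v$ and an exit edge entering $w$;
\item a failure event, determined by which interior vertices are faulty.
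\end{itemize}
Outside the failure event, the exit edge must carry the same bit as the entrance edge, whatever happens elsewhere.

Let $n\mapsto y(n)$ be the affine function whose graph passes through $v$ and $w$. We speak of a \emph{left channel of width $W$} if every interior vertex $(x,n)$ satisfies $y(n)-W\leq x<y(n)$. Right channels are the mirror images. When the slope of $y$ lies in $(-1,1)$, a left channel necessarily uses the left edge at both $v$ and $w$.

We set
$$\ell_0=2^{17},\qquad q=40\,\ell_0\,\varepsilon,\qquad L=\left\lfloor(4332\,q)^{-1/2}\right\rfloor,\qquad W_m=2^{m^2+5m+1}.$$
Note that $W_0=2$ and $W_m=4^{m+2}W_{m-1}$. We assume that $\varepsilon$ is so small that $L\geq2^{12}$.

\begin{lem}\label{chan}
There are even integers $\ell_m\geq\ell_0L^{m(m+1)/2}$, $m\geq1$, such that the following holds for every $m\geq0$. Let $v$ and $w$ be even vertices, with $w$ lying $\ell_m$ layers after $v$, and suppose that the slope of $y$ is at most $2^{-m-1}$ in absolute value. Then there are a left channel and a right channel from $v$ to $w$, of width $W_m$ and with failure probability at most $q$. For $m=0$, the failure probability is at most $\ell_0\varepsilon$.
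\end{lem}

We call these the channels of \emph{order} $m$.

\begin{proof}
By symmetry it is enough to build left channels. We argue by induction on $m$.

For $m=0$, take in each intermediate layer $n$ the rightmost vertex with $x<y(n)$. It is within distance $2$ of $y(n)$. Consecutive positions, including those of $v$ and $w$, differ by an odd integer of absolute value less than $3$. They therefore form a path, along which we put copy gates. This channel fails if one of its interior vertices is faulty.

Now let $m\geq1$. We describe an abstract network, draw it in the lattice using channels of lower order, and bound its failure probability.

\medskip\noindent\emph{The network.}
Let $S_0$ be a single arc. Define $S_{k+1}$ as follows. The source splits into two nodes, and each of these splits into two. From each of the four resulting nodes starts a \emph{branch}, made of $L$ copies of $S_k$ in series. The ends of the four branches are merged in adjacent pairs by AND gates. The two results are merged at the sink by an OR gate. Every node with one incoming arc copies it.

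The network $S_k$ is layered, with $D_k$ layers of arcs, where $D_0=1$ and $D_{k+1}=LD_k+4$. Thus $D_k\geq L^k+4k$. Each level has at most $4^k$ nodes, ordered from left to right, and the arcs respect this order. In each layer, either every node splits in two, or the nodes merge in adjacent pairs, or all arcs are parallel.

We use $S_m$ with one extra arc before its source and one after its sink. This network has levels $0,\ldots,d$, with $d=D_m+2$, and layer $i$ joins level $i-1$ to level $i$. Give layer $i$ the order
$$o_i=\min\left\{(d_i-3)_+,\ m-1\right\},\qquad d_i=\min\{i,\ d+1-i\}.$$
The first three and the last three layers have order $0$, and consecutive orders differ by at most $1$. Each of the two levels adjacent to layer $i$ has at most $\min\{2^{d_i-1},4^m\}\leq4^{o_i+1}$ nodes.

Set $n_i=\ell_{o_1}+\cdots+\ell_{o_i}$ and $\ell_m=n_d$. At least $d-2(m+1)\geq L^m$ layers have order $m-1$. Hence $\ell_m\geq L^m\ell_{m-1}$, which gives the required lower bound on $\ell_m$.

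\medskip\noindent\emph{The drawing.}
We may assume that $v$ lies in layer $0$ of the lattice. Put level $0$ at $v$ and level $d$ at $w$. For $0<i<d$, let $z_i$ be the largest even integer not exceeding $y(n_i)$, and let $\rho_i=4W_{\max\{o_i,o_{i+1}\}}$. Put the nodes of level $i$, from right to left, at the even vertices
$$(z_i-\rho_i,\,n_i),\quad(z_i-2\rho_i,\,n_i),\quad\ldots$$

Consider an arc of a layer of order $o$. Its two ends lie to the left of the line $y$ or on it, at distance at most $2+4^{o+1}\cdot4W_{o+1}\leq W_{o+2}$. So its slope differs from that of $y$ by at most
$$\frac{W_{o+2}}{\ell_o}\leq\frac{2^{o^2+9o+15}}{2^{17}\,2^{6o(o+1)}}\leq2^{-o-2}.$$
Since $o\leq m-1$, the slope of the arc is at most $2^{-o-1}$ in absolute value. By induction, the arc can be replaced by a channel of order $o$. When two arcs of a layer share an end, we take a left channel for the left arc and a right channel for the right arc. In all other cases we take a left channel.

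These channels have disjoint interiors. This is clear for different layers. Two arcs of a layer that share an end have their channels on opposite sides. Two arcs of a layer of order $o$ with no common end are at least $4W_o$ apart at both ends, in the same order. They are therefore at least $4W_o$ apart throughout, while the channels have width $W_o$. The choice of sides also ensures that two channels leaving or entering the same node use its two different lattice edges. So each node can be given its prescribed gate.

All interior vertices lie strictly to the left of $y$. Indeed, layers $1$ and $d$ each consist of one left channel, and the arcs of any other layer of order $o$ are at distance at least $4W_o$ from $y$. Finally, all interior vertices are within distance $2+4^m\cdot4W_{m-1}+W_{m-1}\leq W_m$ of $y$.

\medskip\noindent\emph{The failure probability.}
A copy of $S_0$ fails when its channel fails. A branch of a copy of $S_{k+1}$ is \emph{bad} if one of its $L$ copies of $S_k$ fails, or if one of their $L+1$ terminal nodes is faulty. The copy of $S_{k+1}$ fails if
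\begin{itemize}
\item one of its $12$ arcs outside the branches fails, or
\item one of the $4$ nodes adjacent to its source or its sink is faulty, or
\item at least two of its branches are bad.
\end{itemize}
The formula $(\beta_1\wedge\beta_2)\vee(\beta_3\wedge\beta_4)$ returns $\beta$ as soon as three of its inputs equal $\beta$. By induction on $k$, if a copy does not fail and its source sends $\beta$ along its outgoing arcs, then the gate at its sink computes $\beta$.

We claim that every copy of $S_k$ fails with probability at most $17q$. This is true for $k=0$. If it is true for $k$, then a branch of $S_{k+1}$ is bad with probability at most $17Lq+(L+1)\varepsilon\leq19Lq$. The four branches depend on disjoint sets of vertices. So at least two of them are bad with probability at most
$$6(19Lq)^2=2166L^2q^2\leq q/2.$$
The copy of $S_{k+1}$ therefore fails with probability at most $12q+4\varepsilon+q/2\leq17q$.

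We declare that the new channel fails if $S_m$ fails, if the source or the sink of $S_m$ is faulty, or if one of the two extra arcs fails. The $12$ outer arcs of $S_m$ and the two extra arcs all have order $0$. Hence the failure probability is at most
$$14\ell_0\varepsilon+6\varepsilon+q/2\leq q.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

In a gate system, round $t$ computes layers $2t-1$ and $2t$ of the lattice. Call a vertex faulty if its variable $V$ lies outside $(\delta,1-\delta]$. By (\ref{gate}), any other vertex takes the value of its gate. So Section \ref{channels} applies with $\varepsilon=2\delta$. The vertices of the initial layer are not faulty.

Let $W_m+2\leq N<W_{m+1}+2$ and $x_0=W_m+2$. A left channel of order $m$ from $(x_0,0)$ to $(x_0,\ell_m)$ uses only sites in $\{2,\ldots,N\}$. Let $(x_0,\ell_m)$ copy the exit edge, and give copy gates to all unused vertices. After $\ell_m/2$ rounds, the spin at $x_0$ equals its initial value with probability at least $1-q-\varepsilon>3/4$. The total variation distance between two evolutions is nonincreasing in time, so $\tau(N,\delta)>\ell_m/2$. Consequently
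$$\frac{\log\tau(N,\delta)}{\log N}\geq\frac{\frac12m(m+1)\log L}{(m^2+7m+8)\log2}.$$
The right-hand side tends to $\log L/\log4$ as $N\to\infty$. Since $L\geq c\,\delta^{-1/2}$ for an absolute constant $c>0$, the theorem follows. $\square$

\subsection{Proof of Theorem \ref{infinite}}

Again let $\varepsilon=2\delta$. Consider the infinite network made of one arc followed by a complete binary tree, so that level $i\geq1$ has $2^{i-1}$ nodes. Draw it as in the proof of Lemma \ref{chan}, from $v=(0,0)$, with $y\equiv0$ and $o_i=(i-3)_+$. The verification of the slopes and of disjointness is unchanged. All nodes of this \emph{forward tree} copy their incoming arc.

In the half-plane $n\leq0$, draw the reflection of these nodes and arcs under $n\mapsto-n$. Direct its arcs towards the origin and replace them by channels according to the same rules. In this \emph{backward tree}, the nodes of odd levels get OR gates and the nodes of even levels $i\geq2$ get AND gates. The origin copies its incoming arc. All unused vertices get copy gates.

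Cut either tree at level $2k+1$, and use the words child and grandchild in the direction away from the origin. A node of level $2k+1$ is \emph{unsound} if it is faulty. A node of smaller odd level is unsound if
\begin{itemize}
\item it or one of its two children is faulty, or
\item one of the six arcs joining it to its grandchildren fails, or
\item at least two of its four grandchildren are unsound.
\end{itemize}
Disjoint subtrees are independent, and $3\varepsilon+6q+6(10q)^2\leq10q$. By induction, each node is unsound with probability at most $10q$. Hence, with probability at least $1-12q$, the node of level $1$ is sound, the first arc does not fail and the origin is not faulty. Call this event $\mathcal E$.

\begin{enumerate}
\item Start the system from $\overline\beta$ at layer $-n_{2k+1}$. By induction, every sound node of the backward tree sends $\beta$. So on $\mathcal E$ the origin takes the value $\beta$. This proves the bound along a sequence of starting rounds $s\to-\infty$. By monotonicity, $\P(f_s^0(\overline\beta)(0)=\beta)$ can only increase with $s$, so the bound holds for all $s\leq0$.

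\item Suppose first that $2t=n_{2k+1}$. Let $\phi_t$ read the nodes of level $2k+1$ of the forward tree and evaluate the formula on this tree, with OR at odd levels and AND at even levels. By induction, if a sound node receives $\beta$, the subformula rooted at it has the value $\beta$. So $\phi_t$ returns $\eta(0)$ on $\mathcal E$.

For a general $t$, the decoder first continues the computation without noise from layer $2t$ to a later layer $n_{2k+1}$. This amounts to giving fault probability $0$ to the later vertices, which is allowed in Section \ref{channels}. Only descendants of the origin are read, so $\phi_t$ depends only on the sites in $[-2t,2t]$. $\square$
\end{enumerate}

\subsection{Proof of Proposition \ref{cont}}

\begin{enumerate}
\item Attach to each site a Poisson clock of rate $2$. When the clock at $x$ rings at time $t$, perform the update with $p(\eta)=c_x(t,\eta)/2$ if $\eta(x)=0$, and $p(\eta)=1-c_x(t,\eta)/2$ if $\eta(x)=1$. This produces the prescribed rates. The function $p$ takes values in $[\delta/2,1-\delta/2]$. It is nondecreasing, by attractiveness and because $c_x\leq1$.

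End each round as soon as all the clocks have rung since the end of the previous one. Conditionally on the ring times, {\bf A1-A2} hold with $\delta/2$. Let $T=K^{\lceil\log_b(4N)\rceil}$. By Theorem \ref{upper}, the first $T$ rounds fail to give a constant map with probability at most $1/4$. Each round has mean duration at most $(1+\log N)/2$. By Markov's inequality, these $T$ rounds are unfinished at time $2(1+\log N)T$ with probability at most $1/4$. The bound follows.

\item[2, 3.] Let $h=2\log(1/\delta)$. To a lattice vertex $(x,n)$ with gate $g$, assign the site $x$ during the writing period $[(n-1)h,nh)$ and the reading period $[nh,(n+1)h)$. For a given site, these periods partition the time axis. During the writing period, a clock of rate $1-\delta$ sets the spin to $g(\eta(x-1),\eta(x+1))$. At all times, two clocks of rate $\delta$ set the spin to $0$ and to $1$ respectively. The resulting rates are attractive and lie in $[\delta,1]$.

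Call the vertex faulty if the first clock does not ring during its writing period, or if one of the other two rings during either period. These events are independent, with probability at most
$$e^{-(1-\delta)h}+4\delta h\leq\varepsilon:=10\,\delta\log(1/\delta).$$
A vertex that is not faulty applies its gate to the spins of its parents during their reading period. It then holds the result throughout its own reading period. Hence Section \ref{channels} applies with this $\varepsilon$.

The proofs of Theorems \ref{lower} and \ref{infinite} now give the claims along sequences of times that are multiples of $h$. The possible fault of the initial vertex adds at most $\varepsilon$ to the error probabilities. The claims extend to all times, by monotonicity in the starting time and because the total variation distance is nonincreasing. $\square$
\end{enumerate}

\subsection{Proof of Proposition \ref{broad}}

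Call a vertex faulty if at least one of its outgoing edges flips its bit. These events are independent, with probability at most $\varepsilon=2\delta$. The forward tree in the proof of Theorem \ref{infinite} consists of descendants of the root, and each of its gates reads only vertices of the construction. It is therefore a valid assignment of gates on the grid. The decoder in point 2 of that proof, applied from any layer $n$, recovers the root with probability at least $1-12q=1-O(\delta)$. $\square$

\end{document}
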